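\documentclass[10pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\newcommand{\CH}{{\rm CH}}
\newcommand{\Hom}{{\rm Hom}}
\newcommand{\Ext}{{\rm Ext}}
\newcommand{\cl}{{\rm cl}}
\newcommand{\pr}{{\rm pr}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}

\title{Semistable objects and effectivity of $0$-cycles on cubic surfaces and threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Voisin proved that, on a smooth cubic surface over a field of characteristic $0$, every $0$-cycle of degree $\geq 18$ is effective. She then showed that no such bound exists for quartic threefolds or quartic double solids. We prove that there is one for cubic threefolds: there exists an absolute constant $N$ such that every $0$-cycle of degree $\geq N$ on a smooth cubic threefold over any field is effective. The proof uses a stability condition on the Kuznetsov component. For cubic surfaces, we lower the bound from $18$ to $7$, and to $3$ for cycles which are divisible by $2$ modulo the class of a line section.
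\end{abstract}

\section{Introduction}

Let $X\subset\mathbb{P}^{n+1}$ be a smooth cubic hypersurface over a field $K$. A class in $\CH_0(X)$ is called effective if it contains an effective $0$-cycle defined over $K$. The basic example is the class $h$ of a line section, which has degree $3$. Cassels and Swinnerton-Dyer conjectured that $X$ has a $K$-point as soon as it has a $0$-cycle of degree $1$. For $n=1$, this follows from the Riemann--Roch theorem, which says much more: all classes of positive degree are effective. This paper is concerned with what remains of this stronger statement in dimensions $2$ and $3$.

Coray \cite{coray} showed that a smooth cubic surface over a perfect field with a $0$-cycle of degree $1$ has a closed point of degree $1$, $4$ or $10$. Colliot-Th\'el\`ene \cite{colliot} turned Coray's method into effectivity results for surfaces with a rational point. Using vector bundles of rank $2$, Voisin obtained the following.

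\begin{theo}\label{theovoisin} (See \cite[Theorem 1.5 and Corollary 1.14]{voisin}.) Let $S$ be a smooth cubic surface over a field of characteristic $0$.

(a) If $S$ has a $0$-cycle of degree $1$, it has a closed point of degree $1$ or $4$.

(b) Every class of degree $\geq 18$ in $\CH_0(S)$ is effective.
\end{theo}

Alexeev and Schreieder \cite{AS} recently eliminated the degree $4$ in (a), which proves the Cassels--Swinnerton-Dyer conjecture for surfaces. Together with \cite[Th\'eor\`eme 3.3]{colliot}, in the form given in \cite[Theorem 1.10(a)]{voisin}, their result gives

\begin{theo}\label{theoAS} (See \cite{AS}, \cite{colliot}.) Let $S$ be a smooth cubic surface over a field of characteristic $0$, having a $0$-cycle of degree $1$. Then $S$ has a rational point, and every class of degree $\geq 3$ in $\CH_0(S)$ is effective.
\end{theo}

The situation changes in dimension $3$. Following \cite{voisinunb}, one says that a variety $X$ over $K$ has \emph{bounded $\CH_0$} if there is an integer $N$ such that, for every field $L\supset K$, all classes of degree $\geq N$ in $\CH_0(X_L)$ are effective. Voisin proves in {\it loc.\ cit.} that very general quartic threefolds and quartic double solids have unbounded $\CH_0$. Cubic threefolds, whose geometry is close to that of quartic double solids, are not covered by her results. Our main theorem says that they behave like cubic surfaces.

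\begin{theo}\label{theomain} There exists an integer $N$ with the following property. For every field $K$ and every smooth cubic threefold $X\subset\mathbb{P}^4_K$, every class of degree $\geq N$ in $\CH_0(X)$ is effective. In particular, smooth cubic threefolds have bounded $\CH_0$.
\end{theo}

\begin{rema}{\rm We do not assume that $X$ contains a line or a point. The boundedness is not formal even when $X$ is defined over $\C$, since the universal $\CH_0$ group of a very general complex cubic threefold is nontrivial (see \cite{EGS}, \cite{voisinjems}).}
\end{rema}

\begin{rema}{\rm If $X$ has a $0$-cycle of degree $1$, Theorem \ref{theomain} provides a closed point of degree prime to $3$ and at most $N+1$, as asked in \cite[Question 1.2]{voisinunb}. The theorem is stronger than such a bound, since it controls every rational equivalence class, including the $2$-primary torsion. It falls short of the Cassels--Swinnerton-Dyer conjecture for threefolds, which we do not prove. Moreover, the last step of the proof is a Noetherian induction, so we obtain no numerical value for $N$.}
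\end{rema}

For surfaces, we get the following explicit improvement of Theorem \ref{theovoisin}(b).

\begin{theo}\label{theosurf} Let $S$ be a smooth cubic surface over a field $K$.

(a) Every class of degree $\geq 7$ in $\CH_0(S)$ is effective.

(b) Every class of degree $\geq 3$ in $2\CH_0(S)+\Z h$ is effective.
\end{theo}

The group $\CH_0(S)/\Z h$ is a torsion group. If $\CH_0(S)$ has no $2$-torsion, all its elements have odd order, hence are divisible by $2$. We thus get

\begin{coro} If $\CH_0(S)$ has no $2$-torsion, every class of degree $\geq 3$ in $\CH_0(S)$ is effective.
\end{coro}

We do not know whether the assumption on the $2$-torsion can be removed. The only cases left open are those of degrees $3$ and $6$ on a surface without rational points.

The method of \cite{voisin} consists in replacing a $0$-cycle by a vector bundle, which is easier to move. In dimension $3$, we replace it by a semistable object of the Kuznetsov component of $X$. The numerical classes of these objects lie in a hexagonal lattice. The key point is Proposition \ref{propadd}: two classes in $K_0(X)$ of semistable objects can be added, over the ground field, whenever they make an angle $<2\pi/3$. As obtuse angles are allowed, we can shorten any long class by adding a combination of the classes $[\cO_X(j)]$, and thus arrive in a bounded family. The use of extensions in this lattice comes from the work of Li, Lin, Pertusi and Zhao \cite{LLPZ} on moduli spaces over $\C$. In Section \ref{secback}, we go back from objects to $0$-cycles. The third Chern class only recovers twice the original cycle, and we use the Merkurjev--Suslin theorem to remove this factor. Theorem \ref{theosurf} is proved in Section \ref{secsurf}, independently of Sections \ref{secstab} and \ref{secback}, by means of a vector bundle of rank $3$.

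\section{Generic $0$-cycles and specialization}\label{secspec}

Let $X$ be a smooth cubic hypersurface of dimension $n$ over a field $K$. A closed point $x\in X$ lies on a $0$-dimensional intersection of $n$ hypersurface sections of $X$, so $mh-x$ is effective for some $m$. Hence every class in $\CH_0(X)$ is congruent modulo $h$ to an effective class.

We will use Fulton's specialization map \cite[20.3]{fulton} for a smooth cubic hypersurface over a discrete valuation ring. It preserves the degree, the class $h$ and effectivity (see \cite[Lemme 2.10]{colliot}). It follows for example that, in characteristic $0$, a class which becomes effective over a purely transcendental extension of $K$ is effective over $K$. Lifting to characteristic $0$, as in \cite{ma} and \cite{AS}, gives the following reduction.

\begin{lemm}\label{lechar} It suffices to prove Theorems \ref{theomain} and \ref{theosurf} in characteristic $0$.
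\end{lemm}
\begin{proof} Assume ${\rm char}\,K>0$. Let $R$ be a complete discrete valuation ring of characteristic $0$ with residue field $K$, and lift $X$ to a cubic hypersurface over $R$. By lifting a regular system of parameters at a closed point $x\in X$, we get a finite flat $R$-subscheme with special fiber $x$. The specialization map is thus surjective on $\CH_0$. It remains to lift the given class and to specialize an effective representative of the lift. In Theorem \ref{theosurf}(b), we lift $2z+mh$ by lifting $z$.
\end{proof}

From now on, all fields have characteristic $0$. Let $B_d$ be the $\mathbb{Q}$-scheme parameterizing pairs $(X,Z)$, where $X\subset\mathbb{P}^{n+1}$ is a smooth cubic and $Z\subset X$ is a curvilinear subscheme of length $d$. It is smooth and geometrically irreducible. We denote by $L_d$ its function field and by $(X_d,Z_d)$ the corresponding pair over $L_d$. Thus $Z_d$ is a closed point of degree $d$ of $X_d$. The following principle is used in \cite{colliot} and \cite{voisin}.

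\begin{lemm}\label{legeneric} Let $a,\,b$ be integers such that $aZ_d+bh$ is effective on $X_d$. Then $az+bh$ is effective for every effective $0$-cycle $z$ of degree $d$ on a smooth cubic $X$ of dimension $n$ over a field $K$ of characteristic $0$.
\end{lemm}
\begin{proof} The cycle $z$ is the cycle of a curvilinear subscheme, hence comes from a $K$-point of $B_d$. A regular system of parameters of $B_{d,K}$ at this point provides a chain of discrete valuation rings leading from $K(B_d)$ to $K$. Along this chain, $aZ_d+bh$ specializes to $az+bh$.
\end{proof}

\section{Zero-cycles and semistable objects on cubic threefolds}\label{secstab}

In this section, $K$ is a subfield of $\C$ such that $\C$ is algebraic over $K$, and $X$ is a smooth cubic threefold over $K$. Let $\Gamma\subset K_0(X)$ be the subgroup generated by the classes $[\cO_X(j)]$, $j\in\Z$, and let
$$\cl:\CH_0(X)\rightarrow K_0(X),\qquad x\mapsto[\cO_x],$$
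be the natural map. By the Koszul resolution, $\cl(h)\in\Gamma$.

\subsection{The Kuznetsov component}

The Kuznetsov component of $X$ is the category
$$\cA(X)=\{E\in D^b(X)\,:\,H^*(X,E)=H^*(X,E(-1))=0\}.$$
Its inclusion in $D^b(X)$ has a left adjoint $\pr$, given by the left mutations through $\cO_X(1)$ and $\cO_X$. The functor $\pr$ commutes with field extensions, and $[\pr(E)]\equiv[E]$ modulo $\Gamma$. The Serre functor $\mathsf{S}$ of $\cA(X)$ satisfies
\begin{equation}\label{eqserre} \mathsf{S}^{-1}(E)=\pr(E(2))[-3].\end{equation}

Recall that a stability condition \cite{bridgeland} attaches to each object $E$ a central charge $v(E)\in\C$, which is additive in triangles. Each nonzero semistable object has a phase $\phi(E)\in\mathbb{R}$, with $v(E)\in\mathbb{R}_{>0}\,e^{i\pi\phi(E)}$ and $\phi(E[1])=\phi(E)+1$. Every object has a unique Harder--Narasimhan filtration. The objects whose Harder--Narasimhan factors have their phases in a given interval $(a,a+1]$ form an abelian category, called a heart.

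Bayer, Lahoz, Macr\`i and Stellari \cite{BLMS} constructed a stability condition on $\cA(X_\C)$. We normalize it as in \cite[Section 5.1]{LLPZ}, and we put $\zeta=e^{i\pi/3}$. We will use the following known properties.

\begin{theo}\label{theostab} (a) The central charge $v(E)$ depends only on the numerical class of $E$ and belongs to $\Z[\zeta]$. One has
$$\chi(E,F)=\frac{2}{\sqrt3}\,{\rm Im}\big(\zeta^{-1}\,\overline{v(E)}\,v(F)\big).$$

(b) An object $E$ is semistable of phase $\phi$ if and only if $\mathsf{S}(E)$ is semistable of phase $\phi+\frac53$.

(c) For $x\in X(\C)$, the object $\pr(\cO_x)$ is stable. Its central charge does not depend on $x$ and has modulus $\sqrt3$.

(d) The semistable objects of given central charge and given phase form a bounded family.
\end{theo}

For (a) and (b), see \cite[Section 5]{PY} and \cite[Section 5.1]{LLPZ}. In (c), one has $\pr(\cO_x)=K_x[2]$, where $K_x$ is the kernel of the evaluation map $\cO^4\rightarrow\cI_x(1)$. It satisfies $\chi(K_x,K_x)=-3$, and its stability is proved in \cite[Section 8]{BBF}. Statement (d) says that the moduli stack is of finite type, see \cite[Theorem 21.24 and Section 26]{BLMNPS}.

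By (b) and Serre duality, two semistable objects $E,\,F$ satisfy
\begin{equation}\label{eqvan} \Hom(E,F)\neq0\ \Longrightarrow\ 0\leq\phi(F)-\phi(E)\leq\tfrac53.\end{equation}
The construction of \cite{BLMS} starts from slope stability and only involves the polarization and numerical Chern characters. Therefore ${\rm Gal}(\C/K)$ preserves the central charge, semistability and phases.

We will say that an object $E\in\cA(X)$ is semistable if $E_\C$ is, and we write $v(E)$, $\phi(E)$ for $v(E_\C)$, $\phi(E_\C)$. A class in $K_0(X)$ will be called \emph{semistable} if it is the class of a nonzero semistable object of $\cA(X)$. We stress that this object is required to be defined over $K$, and that the equality of classes takes place in $K_0(X)$, not in its numerical quotient.

\begin{lemm}\label{ledescent} Let $E\in\cA(X)$ be such that $E_\C$ belongs to a heart. Then there are objects $F_1,\ldots,F_r\in\cA(X)$, whose base changes to $\C$ are the Harder--Narasimhan factors of $E_\C$, such that $[E]=\sum_j[F_j]$ in $K_0(X)$.
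\end{lemm}
\begin{proof} The first step of the filtration comes from a morphism $u:F\rightarrow E_L$ defined over a finite Galois extension $L$ of $K$. Let $g\in{\rm Gal}(L/K)$. Over $\C$, the morphisms $u$ and $g^*u$ define the same subobject of $E_\C$ in the heart, by uniqueness of the filtration. As Hom spaces commute with field extensions, there is a unique isomorphism $\theta_g:g^*F\rightarrow F$ over $L$ with $u\circ\theta_g=g^*u$. By uniqueness, the $\theta_g$ satisfy the cocycle condition. They thus define an action of ${\rm Gal}(L/K)$ on $p_*F$, where $p:X_L\rightarrow X$ is the projection.

Since $D^b(X)$ is idempotent complete, the averaging projector cuts out a direct summand $F_1$ of $p_*F$. The decomposition $p^*p_*F=\bigoplus_g g^*F$ gives an isomorphism $p^*F_1\cong F$ compatible with the descent data. The morphism $u$ is Galois invariant, so it descends to a morphism $F_1\rightarrow E$. We conclude by applying induction to its cone.
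\end{proof}

\subsection{Adding semistable classes}

The next proposition is our main tool. Over $\C$, it is shown in \cite[Section 2]{LLPZ} that a nonsplit extension of two stable objects is stable when their classes span a triangle containing no other lattice point. Here we make no such assumption, and we keep track of the field of definition and of the class in $K_0(X)$.

\begin{prop}\label{propadd} Let $a,\,b\in K_0(X)$ be semistable classes such that the angle between $v(a)$ and $v(b)$ is $<2\pi/3$. Then $a+b$ is semistable.
\end{prop}
\begin{proof} Even shifts do not change classes. We can thus represent $a$ and $b$ by semistable objects whose phases lie in a closed interval $I$ of length $<2/3$. Consider all decompositions
$$a+b=[E_1]+\cdots+[E_m]\ \ {\rm in}\ K_0(X),$$
where the $E_i\in\cA(X)$ are nonzero and semistable with phases in $I$. As the $v(E_i)$ are nonzero elements of a lattice, the sum $\sum_i|v(E_i)|$ takes only finitely many values below any given bound. We choose a decomposition for which it is minimal. If all the $E_i$ have the same phase, their direct sum is semistable and we are done.

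Assume to the contrary that $\delta:=\phi(E_2)-\phi(E_1)>0$. As $\delta<2/3$, Theorem \ref{theostab}(a) gives
$$\chi(E_2,E_1)=-\frac{2}{\sqrt3}\,|v(E_1)|\,|v(E_2)|\,\sin\Big(\pi\delta+\frac{\pi}{3}\Big)<0.$$
By (\ref{eqvan}), $\Ext^i(E_2,E_1)=0$ for $i\neq1,\,2$. Hence the $K$-vector space $\Ext^1(E_2,E_1)$ is nonzero, and there is a triangle
\begin{equation}\label{eqtriangle} E_1\rightarrow E\rightarrow E_2\rightarrow E_1[1]\end{equation}
in $\cA(X)$ which does not split over $\C$. Let $F_1,\ldots,F_r$ be the objects attached to $E$ by Lemma \ref{ledescent}. Their phases lie between $\phi(E_1)$ and $\phi(E_2)$, so
$$v(F_j)=\lambda_jv(E_1)+\mu_jv(E_2),\qquad \lambda_j,\,\mu_j\geq0,\qquad \sum_j\lambda_j=\sum_j\mu_j=1.$$
It follows that $\sum_j|v(F_j)|\leq|v(E_1)|+|v(E_2)|$. As we may replace $E_1,\,E_2$ by the $F_j$ in our decomposition, equality holds by minimality. This forces $\lambda_j\mu_j=0$ for all $j$. Thus $r=2$, and the first step $F\subset E_\C$ of the Harder--Narasimhan filtration has the same phase and the same central charge as $E_2$.

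Consider the composite map $F\rightarrow E_\C\rightarrow E_{2,\C}$. It is a morphism between semistable objects of phase $\phi(E_2)$, so its kernel and cokernel are zero or semistable of this phase. The kernel is a subobject of $E_{1,\C}$, which has smaller phase, hence it is zero. The cokernel then has central charge $0$, hence it is zero as well. Thus (\ref{eqtriangle}) splits over $\C$, which is a contradiction.
\end{proof}

\begin{coro}\label{coroclasses} (a) If $z$ is a nonzero effective $0$-cycle on $X$, then $\cl(z)$ is congruent modulo $\Gamma$ to a semistable class $a$ with $|v(a)|=\sqrt3\,\deg z$.

(b) There exists $q_0\in\Z[\zeta]$, with $|q_0|=3\sqrt3$, such that every nonzero element of the lattice $\Lambda=q_0\Z[\zeta]$ is the central charge of a semistable class belonging to $\Gamma$.
\end{coro}
\begin{proof} (a) For a closed point $x\in X$, the object $\pr(\cO_x)_\C$ is a direct sum of Galois conjugate stable objects by Theorem \ref{theostab}(c). Hence $\pr(\cO_x)$ is semistable. The central charges of these objects lie on one ray, so any sum of their classes is semistable.

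(b) By (a) applied to a line section, there is a semistable object $A_0$ with $[A_0]\in\Gamma$, whose central charge $q_0$ has modulus $3\sqrt3$. For $j\geq0$, let $A_j=\mathsf{S}^{-j}(A_0)$. Then $[A_j]\in\Gamma$ by (\ref{eqserre}). The functor $\mathsf{S}$ preserves $|v(E)|^2=-\chi(E,E)$, so Theorem \ref{theostab}(b) shows that $A_j$ is semistable with central charge $\zeta^jq_0$. Any nonzero element of $\Lambda$ can be written as $(m\zeta^j+m'\zeta^{j+1})q_0$ with integers $m,\,m'\geq0$. The class $m[A_j]+m'[A_{j+1}]$ is semistable by Proposition \ref{propadd}.
\end{proof}

\begin{prop}\label{propreduce} For every $z\in\CH_0(X)$, there is a semistable object $E\in\cA(X)$ such that
$$\cl(z)\equiv[E]\ \ {\rm modulo}\ \Gamma,\qquad |v(E)|<45.$$
\end{prop}
\begin{proof} Adding a multiple of $h$, we can assume that $z$ is effective and nonzero. By Corollary \ref{coroclasses}(a), the coset $\cl(z)+\Gamma$ contains semistable classes. Let $a$ be one for which $r=|v(a)|$ is minimal, and assume that $r\geq45$. Write $v(a)=re^{i\theta}$ and consider the circular segment
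$$\Sigma=\Big\{w\in\C\,:\,|w|<r,\ \ {\rm Re}\big(we^{-i(\theta+\pi/6)}\big)>\tfrac{\sqrt3}{2}\,r\Big\}.$$
It contains an open disc of radius $\frac{2-\sqrt3}{4}\,r>3$. The lattice $\Lambda$ is hexagonal with minimal length $3\sqrt3$, so every point of $\C$ is at distance $\leq3$ from $\Lambda$. Hence there exists $q\in\Lambda$ with $v(a)+q\in\Sigma$.

The second inequality defining $\Sigma$ says that ${\rm Re}(qe^{-i(\theta+\pi/6)})>0$. Thus $q\neq0$, and the angle between $q$ and $v(a)$ is $<\pi/2+\pi/6=2\pi/3$. By Corollary \ref{coroclasses}(b), $q=v(b)$ for a semistable class $b\in\Gamma$. By Proposition \ref{propadd}, $a+b$ is semistable. As $|v(a+b)|<r$, this contradicts the choice of $a$.
\end{proof}

\begin{rema}{\rm The argument needs angles larger than $\pi/2$ in Proposition \ref{propadd}. They are allowed because the Serre functor increases the phases by $5/3<2$. For a quartic double solid it increases them by $2$, and the argument fails, as it must by \cite{voisinunb}.}
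\end{rema}

\section{Back to $0$-cycles and the proof of Theorem \ref{theomain}}\label{secback}

\subsection{Comparing $\CH_0$ and $K_0$}

Let $X$ be a smooth cubic threefold over a subfield $K$ of $\C$, and let $F^iK_0(X)$ be the filtration by codimension of support. We recall the following facts (see \cite[Example 15.3.6]{fulton}). The subgroup $F^2K_0(X)$ consists of the classes with trivial rank and trivial $c_1$. The class $-c_2$ induces an isomorphism $F^2/F^3\cong\CH^2(X)$. Finally, $F^3K_0(X)$ is the image of $\cl$, and
\begin{equation}\label{eqc3} c_3(\cl(z))=2z\quad{\rm for}\ z\in\CH_0(X).\end{equation}
We also recall that the Abel--Jacobi map is an isomorphism from $\CH^2(X_\C)_{\rm hom}$ to the intermediate Jacobian $J$ of $X_\C$, which has dimension $5$ (see \cite{BS}, \cite{murre}).

The next lemma is an application of the methods of \cite{MS} and \cite{CTR}.

\begin{lemm}\label{leK} (a) Every element of the kernel of $\CH^2(X)\rightarrow\CH^2(X_\C)$ has finite odd order.

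(b) The map $\cl:\CH_0(X)\rightarrow K_0(X)$ is injective.
\end{lemm}
\begin{proof} Let $NH^3(X)$ be the kernel of $H^3_{\text{\rm \'et}}(X,\Z/2)\rightarrow H^3(K(X),\Z/2)$. The Merkurjev--Suslin theorem and Bloch--Ogus theory give an exact sequence
\begin{equation}\label{eqMS} 0\rightarrow H^1(X,\cK_2)/2\rightarrow NH^3(X)\rightarrow\CH^2(X)[2]\rightarrow0,\end{equation}
which is compatible with field extensions (see \cite[\S18]{MS}, \cite[\S3]{CTtorsion}). Over $\C$, the groups $H^3(X_\C,\Z/2)$ and $\CH^2(X_\C)[2]=J[2]$ both have order $2^{10}$. Hence
\begin{equation}\label{eqoverC} H^1(X_\C,\cK_2)/2=0,\qquad NH^3(X_\C)\cong\CH^2(X_\C)[2].\end{equation}

Let $H$ be a hyperplane section, and let $D\subset H^1(X,\cK_2)$ be the group of classes given by a constant function $\lambda\in K^*$ on $H$. We claim that any $\xi\in NH^3(X)$ which vanishes over $\C$ comes from $D$. Indeed, we have $H^1(X_\C,\Z/2)=0$ and $H^2(X_\C,\Z/2)=\Z/2\cdot[H]$. By the Hochschild--Serre spectral sequence, we can thus write
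$$\xi=\alpha+(\lambda)\cup[H],\qquad \alpha\in H^3(K,\Z/2),\ \ \lambda\in K^*.$$
The second term comes from $D$, and in particular it vanishes at the generic point of $X$. Hence so does $\alpha$. By specialization, $\alpha$ vanishes in the residue field of every closed point of $X$. As $X$ has a closed point of degree $1$ or $3$, we get $\alpha=0$, which proves the claim.

(a) The kernel is a torsion group, by the usual specialization and trace argument. An element of the kernel which is killed by $2$ lifts to some $\xi\in NH^3(X)$. By (\ref{eqoverC}), $\xi$ vanishes over $\C$. It thus comes from $D$, and its image in $\CH^2(X)$ is zero by (\ref{eqMS}).

(b) By (\ref{eqMS}), (\ref{eqoverC}) and the claim, we have
\begin{equation}\label{eqdecomp} H^1(X,\cK_2)=D+2H^1(X,\cK_2).\end{equation}
In the Brown--Gersten--Quillen spectral sequence \cite[\S7]{quillen}, the differentials arriving at $H^3(X,\cK_3)=\CH_0(X)$ come from $H^1(X,\cK_2)$ and from $H^0(X,\cK_1)=K^*$. The elements of $K^*$ and of $D$ come from $K_1(X)$, so all differentials vanish on them. Hence ${\rm Ker}\,\cl$ is the image of $d_2:H^1(X,\cK_2)\rightarrow\CH_0(X)$, and it is $2$-divisible by (\ref{eqdecomp}). It is also killed by $2$ by (\ref{eqc3}). Hence it is zero.
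\end{proof}

\subsection{Bounded families of classes}

We now fix a finitely generated subfield $k\subset\C$ and a smooth cubic threefold $X$ over $k$.

\begin{prop}\label{propfamily} Let $T$ be a $k$-scheme of finite type, let $\cF,\,\cF'$ be coherent sheaves on $X\times T$ which are flat over $T$, and let $\gamma_0\in\Gamma$. For a field $K\supset k$ and $t\in T(K)$, put
$$\gamma_t=[\cF_t]-[\cF'_t]+\gamma_0\in K_0(X_K).$$
There is an integer $N_T$ with the following property. If $k\subset K\subset\C$, $t\in T(K)$, and $z\in\CH_0(X_K)$ satisfies $\cl(z)=\gamma_t$, then $z$ is congruent modulo $h$ to an effective class of degree $\leq N_T$.
\end{prop}
\begin{proof} By Noetherian induction, we can assume that $T$ is integral, and we are free to replace it by a dense open set. In particular, we can assume that $T$ is smooth. The $\gamma_t$ are then the restrictions of a class $\gamma\in K_0(X\times T)$. Their rank and first Chern class do not depend on $t$. We can assume that these are zero, as otherwise no $\gamma_t$ has the form $\cl(z)$. Let $\eta$ be the generic point of $T$, and let
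$$T^0=\{t\in T(\C)\,:\,c_2(\gamma_t)=0\ {\rm in}\ \CH^2(X_\C)\}.$$
This set is Zariski closed in $T_\C$. Indeed, on each connected component of $T_\C$ the cohomology class of $c_2(\gamma_t)$ is constant. If it is zero, the Abel--Jacobi invariant of $c_2(\gamma_t)$ defines a morphism to $J$, and $T^0$ is its fiber over $0$. Any point $t$ as in the statement belongs to $T^0$. So, if the image of $T^0$ in $T$ is not dense, we remove its closure and there is nothing left to prove.

Assume now that this image is dense. As $k$ is countable, some point of $T^0$ lies over $\eta$. In other words, $c_2(\gamma_\eta)$ vanishes over $\C$ for some embedding $k(T)\subset\C$. By Lemma \ref{leK}(a), it is killed by an odd integer $2l+1$. It follows that $(2l+1)\gamma_\eta$ belongs to $F^3K_0(X_{k(T)})$, that is,
\begin{equation}\label{eqw} (2l+1)\gamma_\eta=\cl(w)\end{equation}
for some $0$-cycle $w$ on $X_{k(T)}$. We choose an effective $0$-cycle $u$ on $X_{k(T)}$ and an integer $m$ such that
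\begin{equation}\label{equ} w-l\,c_3(\gamma_\eta)=u-mh\ \ {\rm in}\ \CH_0(X_{k(T)}).\end{equation}
After shrinking $T$, the closures in $X\times T$ of the points appearing in $w$ and $u$ are finite and flat over $T$, and the relations (\ref{eqw}), (\ref{equ}) hold in $K_0(X\times T)$ and $\CH^3(X\times T)$ respectively. They can then be restricted to any $t\in T(K)$, and $u_t$ is effective of degree $\deg u$.

Suppose that $\gamma_t=\cl(z)$. By (\ref{eqw}) and Lemma \ref{leK}(b), we have $w_t=(2l+1)z$. By (\ref{eqc3}), we have $c_3(\gamma_t)=2z$. Hence (\ref{equ}) gives $z=u_t-mh$, and we can take $N_T=\deg u$.
\end{proof}

\begin{prop}\label{propbounded} There is an integer $N$, depending only on $X$ and $k\subset\C$, with the following property. If $k\subset K\subset\C$ and $\C$ is algebraic over $K$, every $z\in\CH_0(X_K)$ is congruent modulo $h$ to an effective class of degree $\leq N$.
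\end{prop}
\begin{proof} By Theorem \ref{theostab}(d), the semistable objects of $\cA(X_\C)$ with $|v|<45$ and phase in $(0,2]$ form a bounded family. For such an object $E$, put
$$\cF_E=\bigoplus_{i\ {\rm even}}\mathcal{H}^i(E),\qquad \cF'_E=\bigoplus_{i\ {\rm odd}}\mathcal{H}^i(E).$$
These sheaves also form a bounded family. They thus have finitely many Hilbert polynomials, and they are all $m$-regular for some integer $m$. These data depend only on $X_\C$.

Let now $K$ and $z$ be as in the statement, and let $E\in\cA(X_K)$ be given by Proposition \ref{propreduce}. After an even shift, its phase lies in $(0,2]$. The sheaves $\cF_E$ and $\cF'_E$ are defined over $K$ and are $m$-regular, so they are quotients over $K$ of sums of a bounded number of copies of $\cO(-m)$. They thus define a $K$-point $t$ of a $k$-scheme $T$, which is a finite union of products of two Quot schemes and is independent of $K$ and $z$.

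Let $s=1-[\cO_X(-1)]$. Then $s^3=\cl(h)$, $s^4=0$, and $\Gamma$ is generated by $1,\,s,\,s^2,\,s^3$. As $\cl(z)\equiv[E]$ modulo $\Gamma$, there are integers $a_i$ such that
$$\cl(z-a_3h)=[\cF_E]-[\cF'_E]+\gamma_0,\qquad \gamma_0=a_0+a_1s+a_2s^2.$$
The Hilbert polynomial of the left-hand side is constant, while that of $s^i$ has degree $3-i$. Hence $a_0,\,a_1,\,a_2$ are determined by the Hilbert polynomials of $\cF_E$ and $\cF'_E$, and only finitely many classes $\gamma_0$ can occur. We conclude by applying Proposition \ref{propfamily} to each of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theomain}] Let $k$ be the function field over $\mathbb{Q}$ of the space of cubic threefolds, and fix an embedding $k\subset\C$. Let $N$ be the integer given by Proposition \ref{propbounded} for the generic cubic threefold, which is defined over $k$.

For any $d$, the field $L_d$ of Section \ref{secspec} is finitely generated over $k$, so it embeds in $\C$ over $k$. Let $K$ be obtained by adjoining to $L_d$ a transcendence basis of $\C$ over $L_d$. By Proposition \ref{propbounded}, there is an integer $b$, with $d+3b\leq N$, such that $Z_d+bh$ is effective over $K$. As $K$ is purely transcendental over $L_d$, this class is effective over $L_d$. By Lemma \ref{legeneric}, any effective $0$-cycle of degree $d$, on any smooth cubic threefold over a field of characteristic $0$, is congruent modulo $h$ to an effective class of degree $\leq N$.

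As $d$ is arbitrary, every class $z$ on such a threefold can be written as $z=z'+mh$, with $z'$ effective of degree $\leq N$. If $\deg z\geq N$, then $m\geq0$ and $z$ is effective. Lemma \ref{lechar} concludes the proof.
\end{proof}

\section{Zero-cycles and rank $3$ vector bundles on cubic surfaces}\label{secsurf}

We prove in this section Theorem \ref{theosurf}. Let $S$ be a smooth cubic surface over a field of characteristic $0$. Recall that $K_S=\cO_S(-1)$, and that for all $l\in\Z$,
$$H^1(S,\cO_S(l))=0,\qquad \chi(\cO_S(l))=1+\tfrac32\,l(l+1).$$
We write $S_d$ for the generic surface $X_d$ of Section \ref{secspec}. Its Picard group is generated by $\cO(1)$. Indeed, the monodromy group of the $27$ lines is the full Weyl group $W(E_6)$, and the fibers of $B_d$ over the space of smooth cubic surfaces are geometrically irreducible.

Let $A(S)\subset\CH_0(S)/\Z h$ be the set of classes of effective $0$-cycles of degree $3$. We start with two classical constructions, in the spirit of \cite{coray}.

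\begin{lemm}\label{lesmall} (a) The set $A(S)$ is a subgroup. It contains the classes of all effective $0$-cycles of degree $6$.

(b) If $z$ is effective of degree $9$, the class of $2z$ belongs to $A(S)$.
\end{lemm}
\begin{proof} (a) The point $Z_6\subset S_6$ lies on a unique twisted cubic, which is thus defined over $L_6$. This curve is not contained in $S_6$, since ${\rm Pic}(S_6)=\Z\cO(1)$. The residual intersection shows that $3h-Z_6$ is effective. By Lemma \ref{legeneric}, $3h-z$ is effective for every effective $z$ of degree $6$ on $S$. In particular, $-(a+b)\in A(S)$ for all $a,\,b\in A(S)$. As $0\in A(S)$, both statements follow.

(b) The point $Z_9\subset S_9$ lies on a unique curve $C\in|\cO(2)|$, which is smooth of genus $4$. The line bundle $\cO_C(2Z_9)(-2)$ has degree $6$, so it has a nonzero section. Hence $2Z_9-4h$ is effective of degree $6$. We conclude by Lemma \ref{legeneric} and (a).
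\end{proof}

The main step is the following.

\begin{prop}\label{prop21} If $z$ is an effective $0$-cycle of degree $21$ on $S$, the class $10h-z$, which has degree $9$, is effective.
\end{prop}

We first explain how this implies the theorem.

\begin{proof}[Proof of Theorem \ref{theosurf}] By Lemma \ref{lechar} and Theorem \ref{theoAS}, we can assume that the characteristic is $0$ and that all $0$-cycles of $S$ have degree divisible by $3$. If $y$ has degree $9$, then $10h-y$ has degree $21$, so it is effective by Theorem \ref{theovoisin}(b). By Proposition \ref{prop21}, $y$ is effective. Any class of degree $\geq7$ is the sum of a class of degree $9$ and of a nonnegative multiple of $h$, so (a) is proved. In particular, every class is congruent modulo $h$ to an effective class of degree $9$. Statement (b) now follows from Lemma \ref{lesmall}(b).
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop21}] By Lemma \ref{legeneric}, we can assume that $S=S_{21}$ and that $z$ is the closed point $Z=Z_{21}$. By Theorem \ref{theoAS}, we can also assume that all $0$-cycles of $S$ have degree divisible by $3$. Since ${\rm Pic}(S)=\Z\cO_S(1)$, the map
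$$\tau=-c_2:K_0(S)\rightarrow\CH_0(S)/\Z h$$
is additive and invariant under tensoring by $\cO_S(1)$. It vanishes on line bundles, and it sends a sheaf of finite length to its cycle.

Let $C\subset S$ be an integral curve and let $L$ be a torsion-free sheaf of rank $1$ on $C$ with $\chi(L)>0$. A nonzero section gives an injection $\cO_C\rightarrow L$, whose cokernel has finite length. As $\tau(\cO_C)=0$, we get that
\begin{equation}\label{eqcurve} \tau(L)\ \text{is the class of an effective cycle of degree}\ \chi(L)-\chi(\cO_C).\end{equation}
When $C$ is a plane section, any torsion-free sheaf $L$ of rank $1$ on $C$ has a twist with $1\leq\chi\leq3$. As $\chi(\cO_C)=0$ and all degrees are divisible by $3$, it follows that
\begin{equation}\label{eqplane} \tau(L)\in A(S)\ \text{if $C$ is a plane section}.\end{equation}

We now construct the vector bundle. As $Z$ is generic and $h^0(S,\cO_S(3))=19$, we have $h^0(S,\cI_Z(3))=0$ and $h^1(S,\cI_Z(3))=2$. By Serre duality, $\Ext^1(\cI_Z(3),\cO_S(-1))$ has dimension $2$. Let
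\begin{equation}\label{eqE} 0\rightarrow\cO_S(-1)^2\rightarrow E\rightarrow\cI_Z(3)\rightarrow0\end{equation}
be the universal extension. The connecting map $H^1(S,\cI_Z(3))\rightarrow H^2(S,\cO_S(-1))^2$ is an isomorphism, so
$$H^*(S,E)=0,\qquad \det E=\cO_S(1),\qquad \tau(E)=-Z.$$
The sheaf $E$ is locally free, by the argument of \cite[Lemma 3.1]{voisin}. Indeed, the extension class is nonzero along $Z$ because $H^1(S,\cO_S(-4))=0$. As $Z$ is the spectrum of a field, the induced map $\cO_S(1)^2\rightarrow\mathcal{E}xt^1(\cI_Z(3),\cO_S)\cong\cO_Z$ is surjective, and thus $\mathcal{E}xt^1(E,\cO_S)=0$.

We have to show that $\tau(E)$ is the class of an effective cycle of degree $9$. This holds in particular if $\tau(E)\in A(S)$. Let $M=\Omega_{\mathbb{P}^3}(1)_{\mid S}$, so that we have an exact sequence
$$0\rightarrow M\rightarrow\cO_S^4\rightarrow\cO_S(1)\rightarrow0.$$
It shows that $H^*(S,M)=0$, $\tau(M)=0$ and $\Hom(M,\cO_S(-1))=0$. As $H^*(S,E)=0$, it also gives $\Hom(M,E)\cong H^1(S,E(-1))$. By (\ref{eqE}), we have
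$$\chi(E(-1))=2\cdot4+(10-21)=-3.$$
Hence there is a nonzero morphism $f:M\rightarrow E$. We distinguish cases according to its generic rank.

\medskip

\emph{The rank is $1$.} The double dual of the image of $f$ is a line bundle $\cO_S(l)\subset E$. As $H^0(S,E)=0$, we have $l<0$. This contradicts $\Hom(M,\cO_S(-1))=0$, so this case does not occur.

\medskip

\emph{The rank is $3$.} The cokernel $L$ of $f$ is a pure sheaf of dimension $1$, with $\chi(L)=0$ and $\tau(L)=\tau(E)$. Its cycle is the curve $C\in|\cO_S(2)|$ defined by $\det f$. Assume first that $C$ is integral. Then $L$ is torsion-free of rank $1$ on $C$, and we have $\chi(L(1))=6$ and $\chi(\cO_C)=-3$. By (\ref{eqcurve}), $\tau(E)$ is the class of an effective cycle of degree $9$. If $C$ is not integral, it is the sum of two integral plane sections, possibly equal. Then $L$ is an extension of two torsion-free sheaves of rank $1$ on these curves, and $\tau(E)\in A(S)$ by (\ref{eqplane}) and Lemma \ref{lesmall}(a).

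\medskip

\emph{The rank is $2$.} The kernel of $f$ is a line bundle $\cO_S(-j)$, with $j\geq1$ since $H^0(S,M)=0$. The image $I$ of $f$ thus satisfies
$$\det I=\cO_S(j-1),\qquad\tau(I)=0,\qquad\chi(I)=-\chi(\cO_S(-j)).$$
Let $G$ be the saturation of $I$ in $E$. It is locally free, it contains $I^{**}$, and $E/G=\cI_W(e)$ for some finite subscheme $W\subset S$ and some integer $e$. As $\Hom(E,\cO_S(-1))=H^2(S,E)^*=0$, we have $e\geq0$. Comparing the determinants of $I$ and $G$, we get
$$0\leq j-1\leq1-e\leq1.$$
Let $V$ be one of the two bundles $I^{**}$, $G$. Then $H^0(S,V)=0$, since $V\subset E$. As $V$ has rank $2$ and effective determinant, $V^*(-1)$ embeds in $V$, so $H^2(S,V)=0$ by Serre duality. Thus $\chi(V)\leq0$. As $\chi(G)=-\chi(\cI_W(e))$, this gives
$$\deg(I^{**}/I)\leq\chi(\cO_S(-j))\leq4,\qquad \deg W\leq\chi(\cO_S(e))\leq4.$$
Both degrees are therefore $0$ or $3$. Hence $\tau(I^{**}/I)$ and $\tau(E/G)=-W$ belong to $A(S)$. Finally, the determinant of the inclusion $I^{**}\subset G$ is a constant or a linear form. So $G/I^{**}$ is zero or is torsion-free of rank $1$ on a plane section, and $\tau(G/I^{**})\in A(S)$ by (\ref{eqplane}). We conclude that
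$$\tau(E)=\tau(I)+\tau(I^{**}/I)+\tau(G/I^{**})+\tau(E/G)\in A(S),$$
which finishes the proof.
\end{proof}

\end{document}
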